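\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{sectconj}{Section Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nul}[theorem]{}

\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\B}{\mathrm B}
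\newcommand{\HH}{\mathrm H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\hSec}{hSec}
\DeclareMathOperator{\Germ}{Germ}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\colim}{colim}

\title{On the $p$-adic Section Conjecture in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth projective variety $X$ over a $p$-adic field is birational to a smooth proper orbifold each of whose Galois sections determines a rational point of $X$.
In particular, $X$ has a point over a finite extension if and only if the fundamental exact sequence of the orbifold splits over that extension.
The proof combines the recent solution of the case of curves with a universality theorem: every projective variety is an image of a fibre of a morphism from a product of curves to an abelian variety.
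We also exhibit smooth projective varieties that are not \'etale $K(\pi,1)$'s and satisfy the Section Conjecture, in both its classical and its homotopical form, over $\QQ$ and over all $p$-adic fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns Galois sections of projective varieties of arbitrary dimension over \emph{$p$-adic fields}, that is, finite extensions of $\QQ_p$.

\begin{nul}
Let $k$ be a field of characteristic $0$ with algebraic closure $\bar k$ and absolute Galois group $\Gal_k$, and let $X/k$ be a geometrically connected variety.
We write $\Sec(X/k)$ for the set of continuous splittings of
\[
1\to\pi_1(X_{\bar k})\to\pi_1(X)\to\Gal_k\to1,
\]
taken up to conjugation by $\pi_1(X_{\bar k})$.
Rational points give splittings, whence the \emph{Kummer map} $\kappa\colon X(k)\to\Sec(X/k)$.
We say that $X/k$ \emph{satisfies the Section Conjecture} if $\kappa$ is bijective.
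\end{nul}

The terminology comes from the following prediction of Grothendieck \cite{Gro}.

\begin{sectconj}
The Kummer map is bijective for smooth projective curves of genus at least $2$ over finitely generated extensions of $\QQ$.
\end{sectconj}

\subsection{The $p$-adic Section Conjecture}

The local analogue for curves was settled in a recent preprint of OpenAI.
The same preprint deduces global cases from it, using results of Stoll \cite{Stoll}.

\begin{theorem}[{\cite[Theorem 1.1 and \S1.4]{OAI}}]\label{thm:curves}
A smooth projective geometrically connected curve $C/k$ of genus at least $2$ satisfies the Section Conjecture in each of the following cases.
\begin{enumerate}
\item The field $k$ is $p$-adic.
\item The field $k$ is a number field, and $C$ has a nonconstant $k$-morphism to an abelian variety with finite Mordell--Weil group and finite Tate--Shafarevich group.
\end{enumerate}
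\end{theorem}

We ask what becomes of Theorem~\ref{thm:curves} in higher dimensions.

\subsection{The Section Conjecture in \'etale homotopy theory}

One proposal is to replace $\pi_1(X)$ by the profinite \'etale homotopy type $\Pi(X)$.
Let $\hSec(X/k)$ be the set of homotopy classes of sections of $\Pi(X)\to\B\Gal_k$.
The Kummer map factors as
\[
X(k)\to\hSec(X/k)\to\Sec(X/k).
\]
Following Holzschuh \cite{Hol}, we say that $X/k$ satisfies the \emph{Section Conjecture in \'etale homotopy theory} if the first map is bijective.
Over $\RR$, where $X(\RR)$ must be replaced by $\pi_0X(\RR)$, he proves the pro-$2$ version for all smooth and all projective varieties, and the full version when they are geometrically nilpotent.
In particular, a real projective variety with a homotopy section has a real point.

This fails over a $p$-adic field $k$.
Since $\Gal_k$ has cohomological dimension $2$, there is no obstruction to lifting an element of $\Sec(X/k)$ to $\hSec(X/k)$.
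Thus even a conic without rational points has homotopy sections, compare \cite{JSchmidt}.
Two questions arise.
Is there a form of the $p$-adic Section Conjecture that applies to every projective variety?
And can a variety that is not an \'etale $K(\pi,1)$ satisfy the conjecture as it stands, over a $p$-adic field or a number field?

\subsection{Overview of results}

We answer both questions affirmatively.
For the first, we allow a birational modification with finite stabilisers.

\begin{theoremA}[\ref{thm:A}]
Let $X$ be a geometrically integral projective variety over a field $k$ of characteristic $0$.
There are a smooth proper Deligne--Mumford stack $\cX$ and a birational morphism $\pi\colon\cX\to X$ such that, for every $p$-adic field $L\supset k$, the map $\pi\colon\cX(L)\to X(L)$ factors as
\[
\cX(L)\xrightarrow{\ \kappa\ }\Sec(\cX/L)\xrightarrow{\ \rho_L\ }X(L).
\]
If $X$ is smooth, then $\rho_L$ is surjective and the following are equivalent.
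\begin{enumerate}
\item $X$ has an $L$-rational point.
\item $\Pi(\cX_L)\to\B\Gal_L$ has a section.
\item $\pi_1(\cX_L)\to\Gal_L$ has a section.
\end{enumerate}
\end{theoremA}

The stack $\cX$ depends neither on $L$ nor on $p$.
If the Section Conjecture holds for curves over all number fields, the same $\cX$ works for all number fields $L\supset k$.

For the second question we obtain a bijection, and no modification is needed.

\begin{theoremB}[\ref{thm:B}, \S\ref{subsec:example}]
For every $d\geq2$ there is a smooth projective geometrically connected variety $X/\QQ$ of dimension $d$, with $X(\QQ)\neq\emptyset$, such that:
\begin{enumerate}
\item $X$ is not an \'etale $K(\pi,1)$. In fact, no \'etale $K(\pi,1)$-variety over $\bar\QQ$ has fundamental group isomorphic to $\pi_1(X_{\bar\QQ})$.
\item $X$ satisfies the Section Conjecture over $\QQ$ and over every $p$-adic field.
\item If $d\geq3$, then $X$ satisfies the Section Conjecture in \'etale homotopy theory over the same fields.
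\end{enumerate}
\end{theoremB}

Both theorems use the following class of varieties.
An \emph{Abel fibre} is a fibre $Z=\Phi^{-1}(0)$ of a morphism $\Phi\colon Y\to A$ from a product of smooth projective curves to an abelian variety.
If the curves have genus at least $2$, then a $p$-adic section of $Z$ gives a point of $Y$ by Theorem~\ref{thm:curves}.
Kummer theory on $A$ forces this point to lie on $Z$.
Our main geometric result says that equations of this special kind suffice to describe every projective variety.

\begin{theoremC}[\ref{thm:C}]
Over an algebraically closed field of characteristic $0$, every irreducible closed subset of $(\PP^1)^N$ is the image of an Abel fibre $Z\subset C_1\times\dots\times C_m$ under a morphism each of whose $N$ coordinates depends on a single factor $C_j$.
In particular, every integral projective variety is the image of an Abel fibre.
\end{theoremC}

\begin{remark}
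We comment on the scope of these results.
\begin{enumerate}
\item Theorem A makes no assumption on the fundamental group or the Kodaira dimension of $X$. It applies, for instance, to all smooth hypersurfaces.
\item In Theorem A we do not prove that every section of $\cX$ is geometric. We prove that every section determines a point of $X$.
\item Theorem C and part (1) of Theorem B are independent of the preprint \cite{OAI}. The other assertions use it, and only through Theorem~\ref{thm:curves}. We prove no new case of the conjecture for curves.
\end{enumerate}
\end{remark}

\subsection{Related work}

Koenigsmann \cite{Koe} proved the birational $p$-adic Section Conjecture for curves; for higher dimensions see Pop \cite{Pop}.
There one considers sections of the absolute Galois group of the function field, or of a quotient that ramifies along infinitely many divisors.
Theorem A shows that a section of the quotient $\pi_1(\cX)$ already produces a point.
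The geometric part of this quotient is topologically finitely generated, and its inertia groups are finite.

Another route to higher dimensions is through iterated fibrations by hyperbolic curves, which are $K(\pi,1)$'s and occur as small open subsets of any smooth variety.
Bresciani \cite{Bre} reduces the Section Conjecture for such fibrations to the case of curves, and develops the theory for Deligne--Mumford stacks; see also Carlson \cite{Car}.
Schmidt and Stix \cite{SS} construct anabelian open neighbourhoods.
They also prove a retraction theorem for isomorphisms between subvarieties of products of curves, which the map $\rho_L$ resembles in form.
In contrast with open neighbourhoods, $\cX$ is proper, so there are no cuspidal sections to account for.

Not every variety is dominated by a product of curves \cite{Schoen}, so the equations in Theorem C cannot be dropped.
The proof adapts an idea from model theory, due to Rabinovich \cite{Rab} and to Hrushovski and Zilber \cite{HZ}: slopes multiply when correspondences are composed, so a field can be recovered once tangency is definable.
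See also \cite{Zil}.
We may use neither negation nor passage to irreducible components, and we detect tangency by linear equivalence instead.
The final reduction to a single arithmetic operation is in the spirit of von Staudt and Mn\"ev.

The complex varieties underlying Theorem B were constructed by Dimca, Papadima and Suciu \cite{DPS}, who determined their topology.
The obstruction theory we use follows Harpaz and Schlank \cite{HS} and P\'al \cite{Pal}.
At the real place of $\QQ$ we rely on \cite{Hol}.

\subsection{Linear overview}

In \S\ref{sec:abel} we prove Theorem C; this section is purely geometric.
In \S\ref{sec:sections} we explain how to evaluate functions at Galois sections, and we compare $\hSec$ with $\Sec$.
Theorems A and B are proved in \S\ref{sec:proofs}.

\subsubsection*{Notation and Conventions}
\begin{enumerate}
\item Unless it is called integral, a \emph{curve} is smooth, projective and geometrically connected. It is \emph{hyperbolic} if its genus is at least $2$.
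\item For $L\supset k$ we abbreviate $\Sec(X_L/L)$ to $\Sec(X/L)$. If $X_L$ is a disjoint union of geometrically connected varieties, this denotes the disjoint union of their sets of sections.
\item The only stacks that occur are quotients $[X'/G]$ by finite groups. Their finite \'etale covers are the $G$-equivariant finite \'etale covers of $X'$, and their homotopy type is the homotopy quotient of $\Pi(X')$ by $G$.
\item For profinite homotopy theory we refer to \cite[\S2]{Hol} and \cite[Appendix E]{SAG}.
\end{enumerate}

\section{Abel fibres}\label{sec:abel}

Throughout this section we work over an algebraically closed field $K$ of characteristic $0$, and we identify closed subsets with their sets of $K$-points.

\subsection{Definable subsets}

\begin{definition}
Let $Y$ and $Y'$ be finite products of curves.
\begin{enumerate}
\item A morphism $u\colon Y'\to Y$ is \emph{split} if each of its coordinates factors through the projection of $Y'$ to one factor. Constant coordinates are allowed.
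\item An \emph{Abel fibre} in $Y'$ is a subset $\Phi^{-1}(0)$, where $\Phi$ is a morphism from $Y'$ to an abelian variety.
\item A subset of $Y$ is \emph{definable} if it is a finite union of images of Abel fibres under split morphisms.
\end{enumerate}
\end{definition}

Definable subsets are closed.
Products, intersections and preimages of Abel fibres are Abel fibres, and $Y'$ is an Abel fibre in itself.

\begin{lemma}\label{lem:closure}
Definable subsets are stable under finite unions, finite products and arbitrary intersections, and under images and preimages by split morphisms.
A closed condition on at most two coordinates cuts out a definable subset.
\end{lemma}

\begin{proof}
Unions, products and images are clear.
Let $T\subset Y$ be cut out by finitely many closed conditions, each involving at most two coordinates.
We claim that $T$ is a finite union of images of split morphisms.
An irreducible closed subset of a product of at most two curves is a point, an integral curve, or the whole product.
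In each case it is the image of a split morphism; in the second case use the normalisation.
This proves the claim for one condition.
After pullback along a split morphism, each remaining condition still involves at most two coordinates, so the claim follows by induction.

Now let $u_i\colon Y_i\to Y$ be split and let $Z_i\subset Y_i$ be Abel fibres, for $i=1,2$.
By the claim, the subset $\{u_1=u_2\}$ of $Y_1\times Y_2$ is the union of the images of finitely many split morphisms $v$.
Hence
\[
Z_1\cap u_1^{-1}(u_2(Z_2))=\bigcup_v(\mathrm{pr}_1\circ v)\bigl(v^{-1}(Z_1\times Z_2)\bigr)
\]
is definable.
Taking $Z_1=Y_1$ gives preimages, and applying $u_1$ gives finite intersections.
Arbitrary intersections reduce to finite ones because $Y$ is noetherian.
\end{proof}

\subsection{Defining multiplication}

The heart of Theorem C is the following statement.

\begin{proposition}\label{prop:mult}
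There is a definable subset $M\subset(\PP^1)^3$ such that
\[
M\cap(\Gm\times\Gm\times\PP^1)=\{(x,y,xy):x,y\in\Gm\}.
\]
\end{proposition}

We first construct a curve on which intersection multiplicities can be read off from divisor classes.

\begin{lemma}\label{lem:testcurve}
Let $A$ be an abelian surface and let $\gamma$ be the numerical class of a nonzero effective divisor.
There is a smooth ample curve $C\subset A$, not of class $\gamma$ and with $\gamma\cdot C\geq2$, that has the following property.
If $\Gamma\subset A$ is an integral curve of class $\gamma$, then $\Gamma|_C$ is the only effective divisor in its linear equivalence class that is supported on $\Gamma\cap C$.
\end{lemma}

\begin{proof}
Fix a very ample divisor $H$ and put $e=\gamma\cdot H$.
Effective divisors on $A$ are nef, so $\gamma^2\geq0$.
Choose $m$ with $mH^2>e$, and then $r\geq2$ such that $r>2\gamma^2$ and $rmH-\gamma$ is ample.
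Let $\mathcal D$ be the projective scheme of nonzero effective divisors $\Theta$ with $\Theta\cdot H\leq e$.
Consider the following condition on a pair $(C,\Theta)\in|rmH|\times\mathcal D$:
\begin{equation}\label{eq:many}
C\cap\Theta\text{ is a finite set with more than }\gamma^2\text{ elements.}\tag{$*$}
\end{equation}
This condition is open.
Indeed, the intersections $C\cap\Theta$ are finite over an open set of pairs and form a finite flat family there, so their number of points is lower semicontinuous.

Let $C_0$ be a sum of $r$ distinct smooth members of $|mH|$, no three of which have a common point.
Any $\Theta\in\mathcal D$ meets each of them, and contains none of them for reasons of degree.
So $C_0\cap\Theta$ is finite with at least $r/2$ elements, and $(C_0,\Theta)$ satisfies \eqref{eq:many}.
Since $\mathcal D$ is proper, a general $C\in|rmH|$ satisfies \eqref{eq:many} for all $\Theta\in\mathcal D$.
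By Bertini's theorem we may take $C$ smooth and connected.
Then $C\cdot H>e$ and $\gamma\cdot C=rme\geq2$.

Let $D\sim\Gamma|_C$ be effective and supported on $\Gamma\cap C$.
Kodaira vanishing gives $\HH^1(A,\cO(\Gamma-C))=0$.
Hence $D=\Gamma'|_C$ for some $\Gamma'\in|\Gamma|$.
Let $\Theta$ be an irreducible component of $\Gamma'$.
Then $\Theta\in\mathcal D$ and $\Theta\cap C\subset\Theta\cap\Gamma$.
If $\Theta\neq\Gamma$, we get
\[
\#(\Theta\cap C)\leq\Theta\cdot\Gamma\leq\Gamma'\cdot\Gamma=\gamma^2,
\]
contradicting \eqref{eq:many}.
Thus $\Gamma'$ is a multiple of $\Gamma$, and comparing degrees gives $\Gamma'=\Gamma$.
\end{proof}

Next we construct a family of divisors whose slopes are products.

\begin{construction}\label{cons:family}
Let $E$ be the elliptic curve $y^2=x^3+1$, with invariant form $\omega=dx/y$.
Let $B$ be the curve $w^2=z^6+1$ of genus $2$.
It has two double covers $\alpha,\beta\colon B\to E$, given by
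\[
\alpha(z,w)=(z^2,w),\qquad\beta(z,w)=(z^{-2},wz^{-3}).
\]
We have $\alpha^*\omega=2z\,dz/w$ and $\beta^*\omega=-2\,dz/w$, so that
\begin{equation}\label{eq:forms}
\alpha^*\omega=-z\,\beta^*\omega.\tag{$**$}
\end{equation}
Their covering involutions are $\iota_\alpha(z,w)=(-z,w)$ and $\iota_\beta(z,w)=(-z,-w)$.
These satisfy $\beta\iota_\alpha=-\beta$ and $\alpha\iota_\beta=-\alpha$.

Put $A=E\times E$, and let $\omega_1,\omega_2$ be the two pullbacks of $\omega$.
For $b=(b',b'')\in B\times B$ set
\[
\nu(b)=(\alpha(b'),\beta(b''))\in A,\qquad F(b)=\beta(b')-\alpha(b'')\in E.
\]
The finite morphism $\nu$ is Galois with group $I=\langle\iota_\alpha\rangle\times\langle\iota_\beta\rangle$.
For $a\in E$ define divisors $D_a=F^*(a)$ on $B\times B$ and $\Gamma_a=\nu_*D_a$ on $A$.
The line bundles $\cO(\Gamma_a)=\mathrm{Nm}_\nu F^*\cO(a)$ form an algebraic family parametrised by $E$.
We denote their common numerical class by $\gamma$.
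\end{construction}

\begin{lemma}\label{lem:slope}
There is a dense open subset $U\subset B\times B$ such that, for $b\in U$ and $a=F(b)$, the following hold.
Both $z(b')$ and $z(b'')$ lie in $\Gm$.
The divisor $\Gamma_a$ is integral and smooth at $\nu(b)$, and its tangent line there is
\[
\omega_1=z(b')z(b'')\,\omega_2.
\]
\end{lemma}

\begin{proof}
For all but finitely many $a$, the divisor $D_a$ is the fibre product of two ramified double covers of $E$ with disjoint branch loci.
It is then smooth and connected.
For the three nontrivial elements $\iota\in I$, the difference $F(\iota b)-F(b)$ equals $-2\beta(b')$, $2\alpha(b'')$ and $-2F(b)$, respectively.
None of these vanishes identically.
Let $U$ be the set of $b$ at which $D_{F(b)}$ is smooth and connected, the three differences are nonzero, and $z(b'),z(b'')\in\Gm$.

For $b\in U$, the morphism $\nu$ is \'etale at $b$, and $b$ is the only point of $D_a$ over $\nu(b)$.
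So $D_a\to A$ is a closed immersion over a neighbourhood of $\nu(b)$.
It follows that $\Gamma_a$ is integral and smooth at $\nu(b)$.
On $D_a$, the pullback of $\beta^*\omega$ from the first factor equals the pullback of $\alpha^*\omega$ from the second.
Applying \eqref{eq:forms} on each factor gives $\nu^*\omega_1=z(b')z(b'')\,\nu^*\omega_2$ on $D_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
Keep the notation of Construction~\ref{cons:family}.
Choose $C\subset A$ as in Lemma~\ref{lem:testcurve} and put $n=\gamma\cdot C\geq2$.
Let $g=\omega_1/\omega_2\colon C\to\PP^1$ be the Gauss map.
Since $C$ is ample, no nonzero global $1$-form on $A$ restricts to zero on $C$.
Thus $g$ is nonconstant, hence surjective.

Put $P=B\times B\times C$.
To $p=(b,c)\in P$ we attach
\[
a(p)=F(b)\in E,\qquad t(p)=c-\nu(b)\in A,
\]
and the translate $\Gamma(p)$ of $\Gamma_{a(p)}$ by $t(p)$.
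The divisor $\Gamma(p)$ has class $\gamma$ and passes through $c$.
The rule $\lambda(p)=\cO(\Gamma(p))|_C$ defines a morphism $\lambda\colon P\to\Pic^n(C)$.
Let $Z\subset P^n$ be the set of tuples of points $p_j=(b_j,c_j)$ such that
\[
a(p_j)=a(p_1)\ \text{ and }\ t(p_j)=t(p_1)\ \text{ for all }j,\qquad
c_1=c_2,\qquad\cO(c_1+\dots+c_n)=\lambda(p_1).
\]
These are equations in the abelian varieties $E$, $A$ and $\Pic^0(C)$, so $Z$ is an Abel fibre.
Let $T\subset P$ be its image under the first projection.

We claim that, for $p=(b,c)$ with $b\in U$,
\[
p\in T\iff g(c)=z(b')z(b'').
\]
By Lemma~\ref{lem:slope}, the right-hand side says that $\Gamma(p)$ and $C$ are tangent at $c$.
Both are smooth at $c$, so it says that $c$ has multiplicity at least $2$ in $\Gamma(p)|_C$.

Suppose that $(p_j)\in Z$ and $p_1=p$.
Then $\Gamma(p_j)=\Gamma(p)$ for all $j$, so every $c_j$ lies on the integral curve $\Gamma(p)$.
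Lemma~\ref{lem:testcurve} gives $c_1+\dots+c_n=\Gamma(p)|_C$.
As $c_1=c_2=c$, the multiplicity of $c$ is at least $2$.
Conversely, suppose that $\Gamma(p)|_C=c_1+\dots+c_n$ with $c_1=c_2=c$.
Choose $b_j\in D_{a(p)}$ with $\nu(b_j)=c_j-t(p)$, taking $b_1=b$.
The tuple of points $(b_j,c_j)$ lies in $Z$.
This proves the claim.

Let $M_0\subset(\PP^1)^3$ be the image of $T$ under the split morphism $z\times z\times g$.
Over the complement of $(z\times z)((B\times B)\setminus U)$, which is dense and open in $\Gm^2$, the set $M_0$ is exactly the graph of multiplication.
Being closed, $M_0$ contains the whole graph.
Let $(x,y)\in\Gm^2$ act on $(\PP^1)^3$ by scaling the coordinates by $x$, $y$ and $xy$.
This action preserves the graph and is transitive on its base $\Gm^2$.
The intersection $M$ of all translates of $M_0$ therefore has the required fibres.
It is definable by Lemma~\ref{lem:closure}.
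\end{proof}

\subsection{Universality}

\begin{theorem}[Theorem C]\label{thm:C}
Let $W\subset(\PP^1)^N$ be closed and irreducible.
There are a product $Y$ of hyperbolic curves, an Abel fibre $Z\subset Y$ and a split morphism $u\colon Y\to(\PP^1)^N$ such that $u(Z)=W$.
\end{theorem}

\begin{proof}
Fix $q\in(\PP^1)^N$, with local ring $\cO_q$.
Let $R\subset\cO_q$ be the set of functions $\varphi$ for which there is a definable subset $G_\varphi\subset(\PP^1)^N\times\PP^1$ that contains the graph of $\varphi$ and has the single point $\varphi(q)$ over $q$.
We show that $R=\cO_q$.

By Lemma~\ref{lem:closure}, $R$ contains every element of $\cO_q$ that depends on one coordinate only.
If $\varphi\in R$ and $h$ is a rational function of one variable that is regular at $\varphi(q)$, then $h(\varphi)\in R$: take the image of $G_\varphi$ under $\mathrm{id}\times h$.
If $\varphi,\psi\in R$ are units of $\cO_q$, then $\varphi\psi\in R$: with $M$ as in Proposition~\ref{prop:mult}, take
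\[
\{(x,y_3):\text{there are }y_1,y_2\text{ with }(x,y_1)\in G_\varphi,\ (x,y_2)\in G_\psi,\ (y_1,y_2,y_3)\in M\}.
\]
Now let $\varphi,\psi\in R$ be arbitrary.
Choose $c,c'\in K$ such that $\varphi+c$, $\psi+c'$ and their sum are units.
The identities
\[
\varphi+\psi=(\varphi+c)\Bigl(1+\frac{\psi+c'}{\varphi+c}\Bigr)-c-c',\qquad
\varphi\psi=\tfrac12\bigl((\varphi+\psi)^2-\varphi^2-\psi^2\bigr)
\]
show that $R$ is a $K$-subalgebra of $\cO_q$.
It contains affine coordinates at $q$, and it contains the inverse of each of its elements not vanishing at $q$.
Hence $R=\cO_q$.

Suppose that $q\notin W$.
On an affine open set that contains $q$ and meets $W$, choose a regular function $\varphi$ that vanishes on $W$ but not at $q$.
The definable set $\{x:(x,0)\in G_\varphi\}$ contains a dense subset of $W$, hence all of $W$, and does not contain $q$.
Intersecting over all $q\notin W$ shows that $W$ is definable.
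Being irreducible, $W$ is the image of a single Abel fibre.
Finally, replace each curve in the ambient product by a hyperbolic curve covering it, and pull back the Abel fibre.
\end{proof}

\begin{nul}\label{nul:sym}
Let $\sigma\colon(\PP^1)^N\to\mathrm{Sym}^N\PP^1=\PP^N$ be the quotient by the symmetric group.
An integral closed subvariety $X\subset\PP^N$ is the image of some irreducible component $W$ of $\sigma^{-1}(X)$.
This gives the last assertion of Theorem C.
\end{nul}

\section{Galois sections and homotopy sections}\label{sec:sections}

\subsection{Germs of sections}

We isolate the two properties of $p$-adic fields that Theorem A needs.

\begin{definition}
A field $L$ of characteristic $0$ is a \emph{Grothendieck field} if, over every finite extension of $L$, the Kummer map is bijective for hyperbolic curves and injective for abelian varieties.
\end{definition}

For an abelian variety $A/L$, the Kummer map is a homomorphism with kernel $\bigcap_n nA(L)$.
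This kernel is trivial if $L$ is $p$-adic, since $A(L)$ is then profinite.
It is trivial for number fields by the Mordell--Weil theorem.
So $p$-adic fields are Grothendieck fields by Theorem~\ref{thm:curves}, and number fields conjecturally are.

\begin{nul}
Let $V$ be a smooth projective scheme over $\bar L$, not necessarily connected.
Choose a model over a finite extension of $L$ and put
\[
\Germ(V)=\colim_{L'}\Sec(V/L'),
\]
where $L'\subset\bar L$ runs through the sufficiently large finite extensions of $L$.
This set does not depend on the model, is functorial in $V$, and receives a natural map from $V(\bar L)$.
It commutes with finite products by the K\"unneth formula for $\pi_1$.
If $V$ is defined over $L$, then $\Gal_L$ acts on $\Germ(V)$.
\end{nul}

For the rest of this subsection, $L$ is a Grothendieck field.
Then $\Germ(Y)=Y(\bar L)$ for every product $Y$ of hyperbolic curves over $\bar L$.

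\begin{lemma}\label{lem:germ-in-fibre}
Let $f\colon V\to Y$ be a morphism to a product of hyperbolic curves whose image lies in an Abel fibre $Z$.
Then $f_*\colon\Germ(V)\to Y(\bar L)$ takes values in $Z(\bar L)$.
\end{lemma}

\begin{proof}
Write $Z=\Phi^{-1}(0)$ with $\Phi\colon Y\to A$, and let $y=f_*(s)$.
Since $\Phi\circ f$ is constant with value $0$, the points $\Phi(y)$ and $0$ have the same image in $\Germ(A)$.
The map $A(\bar L)\to\Germ(A)$ is injective, so $\Phi(y)=0$.
\end{proof}

\begin{construction}[values of functions]\label{cons:value}
Call a morphism $h\colon V\to\PP^1$ \emph{hyperbolic} if its restriction to each connected component $V_0$ factors as $V_0\to C\to\PP^1$ with $C$ a hyperbolic curve.
A germ $s\in\Germ(V_0)$ then gives a point of $C(\bar L)$.
We define $h(s)\in\PP^1(\bar L)$ to be the image of that point.

This does not depend on the factorisation.
If $h|_{V_0}$ is constant, then so is one of the two maps, and $h(s)$ is the constant value.
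Otherwise, let $V_0\to D\to\PP^1$ be the Stein factorisation.
The map $V_0\to C$ factors through a finite morphism $D\to C$.
So $D$ is hyperbolic, and $h(s)$ can be computed on $D$.
\end{construction}

\subsection{Lifting sections to the homotopy type}

For a section $s\colon\Gal_k\to\pi_1(X)$, let $\Lift(s)$ be the space of lifts of $\B s$ along $\Pi(X)\to\B\pi_1(X)$.
Equivalently, it is the space of homotopy fixed points of $\Gal_k$ acting through $s$ on the universal cover of $\Pi(X)$.
The set $\pi_0\Lift(s)$ surjects onto the fibre of $\hSec(X/k)\to\Sec(X/k)$ over $s$.

\begin{lemma}\label{lem:obstruction}
Let $X/k$ be a geometrically connected variety with $\pi_2(\Pi(X))=0$, and let $s$ be a section.
If $k$ is $p$-adic, then $\pi_0\Lift(s)$ has at most one element.
If $k$ is a number field, then the restriction map
\[
\pi_0\Lift(s)\to\prod_{v\ \mathrm{real}}\pi_0\Lift(s_v)
\]
is injective.
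\end{lemma}

\begin{proof}
Put $S=\B\Gal_k$ and $S_\infty=\coprod_{v\ \mathrm{real}}\B\Gal_{k_v}$, the latter being empty in the $p$-adic case.
For every finite Galois module $M$, the relative cohomology group $\HH^i(S,S_\infty;M)$ vanishes for $i\geq3$.
For $p$-adic fields this holds because the cohomological dimension is $2$.
For number fields, the map $\HH^i(k,M)\to\bigoplus_{v\ \mathrm{real}}\HH^i(k_v,M)$ is bijective for $i\geq3$ and surjective for $i=2$, see \cite[I.4.10, I.4.16]{Milne}.

Filter each higher homotopy group of $\Pi(X)$ by open $\pi_1(X)$-submodules.
This refines the Postnikov tower of $\Pi(X)\to\B\pi_1(X)$ to a well-ordered tower, continuous at limit stages, whose successive fibres have the form $K(M,i)$ with $M$ finite and $i\geq3$.
Take two lifts of $s$ and a homotopy between their restrictions to $S_\infty$.
We extend this homotopy to $S$ by induction along the tower.
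At a successor stage the obstruction lies in $\HH^i(S,S_\infty;M)=0$.
At a limit stage we take the limit of the homotopies already constructed.
\end{proof}

The real factors can be computed with the following results.

\begin{recollection}[{\cite[Theorem A, \S2.2 and \S4.1]{Hol}}]\label{rec:real}
Write $G=\Gal_\RR$.
\begin{enumerate}
\item For a smooth variety $V/\RR$, the natural map $\pi_0V(\RR)\to\pi_0\bigl((\Pi(V_\CC)^\wedge_2)^{hG}\bigr)$ is bijective.
\item If $T$ is a simply connected profinite homotopy type with $G$-action and $T^{hG}\neq\emptyset$, then $\pi_0(T^{hG})\to\pi_0\bigl((T^\wedge_2)^{hG}\bigr)$ is bijective.
\end{enumerate}
\end{recollection}

\begin{lemma}\label{lem:real}
Let $V/\RR$ be smooth, projective and geometrically connected, and let $y\in V(\RR)$ have section $s_y$.
Let $\widetilde V$ be the limit of the geometrically connected finite \'etale covers $V'\to V$ equipped with a real point over $y$.
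Then $\Lift(s_y)$ is connected if and only if the compact space $\widetilde V(\RR)=\lim V'(\RR)$ is connected.
\end{lemma}

\begin{proof}
The scheme $\widetilde V_\CC$ is the universal pro-\'etale cover of $V_\CC$.
So $T=\lim\Pi(V'_\CC)$ is simply connected, and $\Lift(s_y)$ is the nonempty space underlying $T^{hG}$.
Pro-$2$ completion, homotopy fixed points and $\pi_0$ commute with cofiltered limits of profinite homotopy types.
Recollection~\ref{rec:real} therefore gives
\[
\pi_0\Lift(s_y)=\pi_0\bigl((T^\wedge_2)^{hG}\bigr)=\lim\pi_0V'(\RR)=\pi_0\widetilde V(\RR).\qedhere
\]
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proofs}

\subsection{Orbifold models}

\begin{theorem}[Theorem A]\label{thm:A}
Let $X$ be a geometrically integral projective variety over a field $k$ of characteristic $0$.
There are a smooth projective $k$-scheme $X'$ with an action of a finite group $G$, and a birational morphism $\pi\colon\cX=[X'/G]\to X$, such that:
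\begin{enumerate}
\item For every Grothendieck field $L\supset k$ there is a map $\rho_L\colon\Sec(\cX/L)\to X(L)$ with $\rho_L\circ\kappa=\pi$.
\item For every field $L\supset k$, every smooth $L$-point of $X$ lifts to $\cX(L)$.
\end{enumerate}
\end{theorem}

This implies the statement in the introduction.
Indeed, if $X$ is smooth, the composite
\[
\cX(L)\to\hSec(\cX/L)\to\Sec(\cX/L)\to X(L)
\]
is surjective, so either all four sets are empty or none is.

\begin{proof}
\emph{Construction of $\cX$.}
Embed $X$ in $\PP^N$, and let $W\subset(\PP^1)^N_{\bar k}$ be as in \ref{nul:sym}.
Choose $Z\subset Y$ and $u$ as in Theorem~\ref{thm:C}.
Let $Z_0\subset Z$ be the closure of a closed point of the generic fibre of $Z\to W$.
All these data descend to a finite extension $k_1$ of $k$.
We regard $Z_0$ as an integral projective $k$-scheme.
Then $\sigma u\colon Z_0\to X$ is surjective and generically finite.

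Let $F'$ be a Galois closure of the function field of $Z_0$ over $k(X)$, with group $G$.
The closure of $\operatorname{Spec}F'$ in the product over $k$ of copies of $Z_0$ indexed by $G$ is a projective model of $F'$ with a $G$-action.
Let $X'$ be a projective $G$-equivariant resolution of this model.
It maps to $Z_0$, and the composite $X'\to X$ is $G$-invariant.
This composite is a $G$-torsor over a dense open subset $X^\circ\subset X$.
Hence $\cX=[X'/G]$ is smooth, proper, geometrically connected and birational to $X$.

\smallskip
\emph{Evaluating germs.}
Let $x=(x_1,\dots,x_N)\colon X'\to(\PP^1)^N_k$ be the morphism induced by $u$.
Let $L\supset k$ be a Grothendieck field and put $V=X'\times_k\bar L$.
Each connected component of $V$ maps to $Z_\tau\subset Y_\tau$, where the subscript denotes base change along some $k$-embedding $\tau\colon k_1\to\bar L$.
Since $u$ is split, the morphisms $x_i\colon V\to\PP^1$ are hyperbolic.
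Using Construction~\ref{cons:value}, define
\[
\rho\colon\Germ(V)\to\PP^N(\bar L),\qquad\rho(s)=\sigma(x_1(s),\dots,x_N(s)).
\]
If $y\in Y_\tau(\bar L)$ is the image of $s$, then $\rho(s)=\sigma u_\tau(y)$.
By Lemma~\ref{lem:germ-in-fibre}, the point $y$ lies on $Z_\tau$.
As $\sigma u$ maps the \emph{whole} of $Z$ into $X$, we conclude that $\rho(s)\in X(\bar L)$.

The $x_i$ are defined over $k$, and their values at germs involve no choices.
So $\rho$ is $\Gal_L$-equivariant.
For $g\in G$ we have $\sigma\circ x\circ g=\sigma\circ x$.
Comparing at the generic point of $X'$, we see that the $x_i\circ g$ are a permutation of the $x_i$.
So $\rho$ is also $G$-invariant.

\smallskip
\emph{Descent.}
Let $s\colon\Gal_L\to\pi_1(\cX_L)$ be a section.
Let $P$ be the fibre of the $G$-torsor $X'_L\to\cX_L$ at the $\bar L$-valued base point.
It carries a simply transitive action of $G$ and a commuting action of $\pi_1(\cX_L)$.
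The stabiliser of $p\in P$ for the latter is $\pi_1(X'_L,p)$.
An open subgroup of $\Gal_L$ maps into this stabiliser under $s$, which defines a germ $s_p\in\Germ(V)$.
The map $p\mapsto s_p$ is equivariant for $G$, and also for $\Gal_L$ acting on $P$ through $s$.
Hence $\rho(s_p)$ is independent of $p$ and fixed by $\Gal_L$.
We put $\rho_L(s)=\rho(s_p)\in X(L)$.

Conjugating $s$ permutes the germs $s_p$, so $\rho_L$ is defined on $\Sec(\cX/L)$.
If $s$ comes from $\xi\in\cX(L)$, then the $s_p$ are the germs of the points of $V$ over $\xi$, and so $\rho_L(s)=\pi(\xi)$.
This proves (1).

\smallskip
\emph{Lifting points.}
Part (2) is the Lang--Nishimura argument for tame stacks, compare \cite{BV}.
Given a smooth point $a\in X(L)$, choose an $L[[t]]$-point of $X$ that specialises to $a$ and has its generic point in $X^\circ$.
Pulling back $X'$ gives a $G$-torsor over $L((t))$.
As $L$ has characteristic $0$, this torsor becomes unramified over $L((t^{1/n}))$ for some $n$.
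It then extends to a $G$-torsor $Q$ over $L[[t^{1/n}]]$.
The scheme $Q$ is a disjoint union of spectra of discrete valuation rings, and $X'$ is proper.
So the equivariant map from the generic fibre of $Q$ to $X'$ extends to $Q$.
Its special fibre is an $L$-point of $\cX$ over $a$.
\end{proof}

\subsection{Abel fibres over an elliptic curve}

For a general Abel fibre $Z\subset Y$ we have no control of the kernel of $\pi_1(Z)\to\pi_1(Y)$.
We now turn to a case in which it is trivial.

\begin{nul}\label{nul:DPS}
Let $k$ be a $p$-adic field or a number field, and fix an embedding $\bar k\subset\CC$.
Let $E/k$ be an elliptic curve, let $d\geq2$, and let $f_j\colon C_j\to E$ be ramified double covers for $0\leq j\leq d$.
The curves $C_j$ are hyperbolic.
Put
\[
Y=C_0\times\dots\times C_d,\qquad\Phi\colon Y\to E,\quad\Phi(y_0,\dots,y_d)=\sum_jf_j(y_j).
\]
A point is critical for $\Phi$ if and only if each $y_j$ is critical for $f_j$, so $\Phi$ has finitely many critical points.
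Let $e\in E(k)$ be a regular value and put $X=\Phi^{-1}(e)$.

Write $\Gamma$ for the topological fundamental group of $Y(\CC)$.
By \cite[Theorem C and \S4]{DPS}, the manifold $X(\CC)$ is connected, and its fundamental group $N$ is the kernel of the surjection $\Phi_*\colon\Gamma\to\ZZ^2$.
Moreover, its homotopy groups vanish in degrees $2\leq i<d$.
\end{nul}

We transfer these facts to the \'etale setting by the Riemann existence theorem.
Recall that a group is \emph{good} if it has the same cohomology with finite coefficients as its profinite completion.
Finite products of surface groups are good, and so is $\ZZ^2$.

\begin{proposition}\label{prop:homotopy-type}
In the situation of \ref{nul:DPS}, the following hold.
\begin{enumerate}
\item The sequence $1\to\pi_1(X_{\bar k})\to\pi_1(Y_{\bar k})\to\pi_1(E_{\bar k})\to1$ is exact.
\item $\pi_i(\Pi(X))=0$ for $2\leq i<d$.
\item For every prime $\ell$, the total cohomology $\HH^*(\pi_1(X_{\bar k}),\FF_\ell)$ is infinite-dimensional.
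Hence $\pi_1(X_{\bar k})$ is not the fundamental group of an \'etale $K(\pi,1)$-variety over $\bar k$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The group $N$ is finitely generated.
So each subgroup of finite index in $N$ contains one, say $N_0$, that is normal in $\Gamma$.
The quotient $\Gamma/N_0$ is an extension of $\ZZ^2$ by a finite group, hence residually finite.
Therefore the groups $N'=N\cap\Gamma'$, with $\Gamma'\subset\Gamma$ of finite index, are cofinal among the subgroups of finite index in $N$.
This says that $\widehat N\to\widehat\Gamma$ is injective, and profinite completion is right exact.

(2) Let $X'$ be the cover of $X(\CC)$ with group $N'=N\cap\Gamma'$.
For $q<d$ we have $\HH^q(N',\FF_\ell)=\HH^q(X',\FF_\ell)$, which is finite.
Take the colimit over $\Gamma'$ of the spectral sequences
\[
\HH^r(\Gamma'/N',\HH^q(N',\FF_\ell))\Longrightarrow\HH^{r+q}(\Gamma',\FF_\ell).
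\]
Its abutment vanishes in positive degrees because $\Gamma$ is good.
We can shrink $\Gamma'/N'\cong\ZZ^2$ to any subgroup of finite index without changing $N'$.
So, for $q<d$, the colimit has $E_2^{r,q}=0$ when $r>0$, and $E_2^{0,q}=\colim\HH^q(X',\FF_\ell)$.
It follows that $\colim\HH^q(X',\FF_\ell)=0$ for $0<q<d$ and all $\ell$.
This colimit is the cohomology of the universal cover of $\Pi(X)$.
The profinite Hurewicz theorem gives the claim.

(3) Suppose that $\HH^*(\widehat N,\FF_\ell)$ is finite-dimensional.
Every finite $\FF_\ell$-representation of $\widehat\ZZ{}^2$ has Euler characteristic $0$.
The Hochschild--Serre spectral sequence of (1) then gives $\chi(\widehat\Gamma,\FF_\ell)=0$.
But by goodness, $\chi(\widehat\Gamma,\FF_\ell)=\prod_j(2-2g(C_j))\neq0$.
The last assertion holds because the total \'etale cohomology of a variety over $\bar k$ with $\FF_\ell$-coefficients is finite.
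\end{proof}

\begin{lemma}\label{lem:real-connected}
Let $v$ be a real place of $k$ at which $f_0$ has no real critical point.
Then $\Lift(s_y)$ is connected for every $y\in X(k_v)$.
\end{lemma}

\begin{proof}
We work over $k_v=\RR$.
After translating the maps $f_j$, we may assume that $f_j(y_j)=0$ for all $j$ and that $e=0$.
Form the pointed covers $\widetilde X$, $\widetilde C_j$ and $\widetilde E$ of Lemma~\ref{lem:real}.
Here $\widetilde E$ is the limit of the multiplication maps on $E$, so it is a group scheme.
The $f_j$ lift to pointed morphisms $\tilde f_j\colon\widetilde C_j\to\widetilde E$.
By Proposition~\ref{prop:homotopy-type}(1),
\[
\widetilde X=\Bigl\{\sum\nolimits_j\tilde f_j=0\Bigr\}\subset\prod\nolimits_j\widetilde C_j.
\]
Curves of positive genus are \'etale $K(\pi,1)$'s, so their spaces of lifts are contractible.
By Lemma~\ref{lem:real}, the spaces $\widetilde C_j(\RR)$ and $\widetilde E(\RR)$ are connected.

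Let $S$ be the identity component of $E(\RR)$, a circle.
Connected profinite coverings of $S$ correspond to transitive profinite $\widehat\ZZ$-sets.
The covering $\widetilde E(\RR)\to S$ is connected and contains the limit of the multiplication maps on $S$.
It therefore corresponds to $\widehat\ZZ$ itself.
By assumption, the component of $C_0(\RR)$ through $y_0$ is a finite covering of $S$.
So $\widetilde C_0(\RR)\to S$ is a connected profinite covering as well.
An equivariant map from a transitive $\widehat\ZZ$-set to $\widehat\ZZ$ is bijective.
Hence $\tilde f_0$ is a homeomorphism on real points.

Solving for the zeroth coordinate identifies $\widetilde X(\RR)$ with the connected space $\prod_{j\geq1}\widetilde C_j(\RR)$.
We conclude by Lemma~\ref{lem:real}.
\end{proof}

\begin{theorem}[Theorem B, general form]\label{thm:B}
In the situation of \ref{nul:DPS}, suppose that the curves $C_j/k$ satisfy the Section Conjecture, as is always the case when $k$ is $p$-adic.
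\begin{enumerate}
\item The variety $X/k$ satisfies the Section Conjecture.
\item Suppose also that $d\geq3$ and that $f_0$ has no real critical point at any real place of $k$.
Then $X/k$ satisfies the Section Conjecture in \'etale homotopy theory.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The Kummer map of $Y$ is bijective, so that of $X$ is injective.
The image of $\pi_1(X)$ in $\pi_1(E)$ is the image of a section $s_e$ attached to $e$.
By Proposition~\ref{prop:homotopy-type}(1), the group $\pi_1(X)$ is the full preimage of $s_e(\Gal_k)$ in $\pi_1(Y)$.

Let $s$ be a section of $\pi_1(X)$.
As a section of $\pi_1(Y)$, it comes from a point $y\in Y(k)$.
The points $\Phi(y)$ and $e$ have the same Kummer class, so they are equal and $y\in X(k)$.
Choose a section $s_y$ of $\pi_1(X)$ attached to $y$.
Then $s=\delta s_y\delta^{-1}$ for some $\delta\in\pi_1(Y_{\bar k})$.
Both $s$ and $s_y$ map to $s_e$, so $\Phi_*(\delta)$ is a Galois-invariant element of the Tate module of $E$.
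It is zero because $E(k)$ has finite torsion.
Thus $\delta\in\pi_1(X_{\bar k})$, and $s=\kappa(y)$ in $\Sec(X/k)$.

(2) By (1), it suffices to show that $\Lift(s_y)$ is connected for every $y\in X(k)$.
We have $\pi_2(\Pi(X))=0$ by Proposition~\ref{prop:homotopy-type}(2).
Now apply Lemma~\ref{lem:obstruction}, together with Lemma~\ref{lem:real-connected} at the real places.
\end{proof}

\subsection{An example over $\QQ$}\label{subsec:example}

\begin{proof}[Proof of Theorem B]
Let $E/\QQ$ be the elliptic curve $y^2=x^3+1$.
It has six rational points, complex multiplication, and analytic rank $0$.
Its Tate--Shafarevich group is therefore finite \cite{Rubin}.
Consider the curve of genus $2$ and the double cover
\[
C\colon w^2=(z^2-2)^3+1,\qquad f\colon C\to E,\quad f(z,w)=(z^2-2,w).
\]
By Theorem~\ref{thm:curves}, the curve $C$ satisfies the Section Conjecture over $\QQ$ and over every $p$-adic field.
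The critical points of $f$ are $(0,\pm\sqrt{-7})$, which are not real.

Take $f_j=f$ for all $j$ in \ref{nul:DPS}, and take $e=(2,3)$.
The critical values of $\Phi$ are multiples of the point $(-2,\sqrt{-7})$, so complex conjugation sends each of them to its negative.
The point $e$ is real and $2e\neq0$, so $e$ is a regular value.
Hence
\[
X=\{(y_0,\dots,y_d)\in C^{d+1}:f(y_0)+\dots+f(y_d)=e\}
\]
is smooth, projective and geometrically connected of dimension $d$.
The two points at infinity of $C$ are rational and map to $0$, and $f(2,3)=e$.
So $X(\QQ)\neq\emptyset$.
Assertion (1) of Theorem B is Proposition~\ref{prop:homotopy-type}(3).
Assertions (2) and (3) follow from Theorem~\ref{thm:B}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm:B} passes from a point attached to a section to a conjugacy of sections by using the injectivity of $\pi_1(X)\to\pi_1(Y)$.
We have no such statement for the varieties produced by Theorem C.
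Whether the stack in Theorem A can be chosen so that all of its sections are geometric remains open.
\end{remark}

\end{document}
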